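\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\dist}{dist}

\subjclass[2020]{46B03, 46B15, 46B42}
\keywords{Complemented subspace, unconditional basis, Banach lattice, indecomposable Banach space}

\begin{document}

\title[An indecomposable complemented subspace]{An indecomposable complemented subspace of a space with an unconditional basis}
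\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a reflexive Banach space with a $1$-unconditional basis which has an infinite-dimensional indecomposable complemented subspace $Z$. Thus the Complemented Subspace Problem, both for Banach lattices and for unconditional bases, fails hereditarily: no infinite-dimensional complemented subspace of $Z$ is isomorphic to a Banach lattice.
\end{abstract}

\maketitle

\section{Introduction and main results}

The Complemented Subspace Problem asks how much of the structure of a Banach lattice passes to the range of a projection. Plebanek and Salguero-Alarc\'on \cite{PS} found a complemented subspace of a $C(K)$-space which is not isomorphic to a $C(K)$-space, and De Hevia, Mart\'inez-Cervantes, Salguero-Alarc\'on and Tradacete \cite{HMST} proved that it is not isomorphic to any Banach lattice; see also the survey \cite{HT}. Acuaviva then showed that both summands of a $C(K)$-space may fail to be lattices \cite{A1}, and gave separable counterexamples inside $L_1[0,1]$ \cite{A2}.

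All these examples still split off classical spaces. The first ones lie in $C(K)$ with $K$ scattered, so they contain complemented copies of $c_0$, while the last ones contain complemented copies of $\ell_1$. We show that a complemented subspace need not split at all, even when the ambient lattice is separable, reflexive and atomic. Recall that a Banach space is \emph{indecomposable} if it is not the direct sum of two infinite-dimensional closed subspaces. Our spaces are real.

\begin{theorem}\label{th:main}
There is a reflexive Banach space $X$ with a $1$-unconditional basis which has an infinite-dimensional indecomposable complemented subspace $Z$.
\end{theorem}

An infinite-dimensional reflexive Banach lattice is the sum of two infinite-dimensional bands. Moreover, a reflexive space with an unconditional basis is complemented in a reflexive space with a symmetric basis \cite[Section 3.b]{LT}. Hence we get the following.

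\begin{corollary}
There is an infinite-dimensional complemented subspace $Z$ of a reflexive space with a symmetric basis such that no infinite-dimensional complemented subspace of $Z$ is isomorphic to a Banach lattice, or to its own square.
\end{corollary}

In particular $Z$ has no unconditional basis, which answers \cite[Problem 1.d.5]{LT} negatively. To our recollection a negative answer to that problem has also been announced by Acuaviva; we have not been able to consult that work, and claim no priority for this consequence.

Theorem \ref{th:main} cannot be improved to make $Z$ hereditarily indecomposable, since every infinite-dimensional subspace of $X$ contains an unconditional basic sequence. It should be compared with the indecomposable, unconditionally saturated space of Argyros and Manoussakis \cite{AM}, and with Koszmider's indecomposable $C(K)$-spaces \cite{K}, which are necessarily nonseparable.

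\section{Organization and sketch of the proof of Theorem \ref{th:main}}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:technical} contains three independent tools. We define $X$ and $Z$ in Section \ref{sec:construction}, and prove that $Z$ is indecomposable in Section \ref{sec:proof}.

The basis of $X$ is indexed, essentially, by a tree. The projection onto $Z$ is close to a matrix $P+\Delta$, whose two terms have different roles.

The matrix $P$ comes from a telescoping sum of biased-coin convolutions. It forces every infinite-dimensional summand of $Z$ to be present at \emph{every} late level of the tree, below a fixed proportion of the children of some node. Telescoping projections go back to Pe\l czy\'nski \cite{P}, and the use of these convolutions to Rosenthal \cite{R}. The two ideas are also combined in \cite{A2}.

The perturbation $\Delta$ prevents two summands from being present at the same time. At certain levels it links the subtrees of different nodes by copies of one Toeplitz idempotent $\Pi$. By Ramsey's theorem, a splitting of $Z$ would be almost Toeplitz on one of these copies. It would then split a vector bundle whose Euler class does not allow this. The use of the Euler class is inspired by Villadsen \cite{V}.

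Finally, the norm is of Gowers--Maurey type \cite{GM1,GM2}. It ensures that a bounded operator can only move vectors where $P+\Delta$ and the diagonal operators move them.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coordinates and averaging.}
We write $\one_F$ for the projection onto a set $F$ of coordinates. A \emph{multiplier} is a diagonal operator with entries in $[-1,1]$. Let $T$ act on a space with a $1$-unconditional basis and let $(F_u)$ be disjoint sets of coordinates. Averaging over signs shows that $\norm{\sum_u\one_{F_u}T\one_{F_u}}\le\norm T$. If $I$ is a uniformly random set of indices and $F_I=\bigcup_{u\in I}F_u$, then
\begin{equation}\label{eq:decouple}
\sum_{u\ne v}\one_{F_u}T\one_{F_v}=4\,\E\,\one_{F_{I^c}}T\one_{F_I}.
\end{equation}

\subsection{Almost idempotents.}\label{sub:idem}
Let $A$ be an operator, $D=A^2-A$ and $\norm D\le1/8$. Since $(2A-I)^2=I+4D$, the binomial series defines an idempotent
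\[
\widehat A=\tfrac12\bigl(I+(2A-I)(I+4D)^{-1/2}\bigr).
\]
It is a limit of polynomials in $A$ without constant term, and $\widehat A=A+BD$ with $\norm B\le4\norm A+2$.

\subsection{Toeplitz matrices.}
Let $F(\lambda)=\sum_\alpha F_\alpha\lambda^\alpha$ be a power series in $d$ variables whose coefficients are operators on a Euclidean space. Put $\Lambda_n=\{0,\dots,n-1\}^d$, $|\alpha|=\sum_i\alpha_i$ and
\[
F^{[n]}=(F_{\beta-\alpha})_{\beta,\alpha\in\Lambda_n},
\]
where $F_\gamma=0$ if $\gamma$ has a negative entry. The map $F\mapsto F^{[n]}$ is multiplicative, and $\sup_n\norm{F^{[n]}}$ is the supremum norm of $F$ on the polydisc $\mathbb D^d$.

\subsection{Biased coins.}
Finite sets carry the uniform probability. For $j\ge1$ put $\rho_j=1/(j+3)$, $b_j=(j+3)^{3j}$ and $C_j=\{-1,1\}^{b_j}$. Consider the Markov matrix
\[
\Theta_j(z,z')=\prod_{i\le b_j}\frac{1+\rho_jz_iz_i'}2\qquad(z,z'\in C_j).
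\]
Its $t$-th power is obtained by replacing $\rho_j$ with $\rho_j^t$. We need two facts, the second of which follows from Chebyshev's inequality.
\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} On $L_2(C_j)$ we have $\norm{\Theta_j-\E}=\rho_j$. The entries of $\Theta_j^t$, $t\ge1$, tend to zero uniformly as $j\to\infty$.
\item\label{N2} Fix $1\le t<t'$ and let $A(z,t)=\{z':\langle z,z'\rangle\ge b_j\rho_j^t/2\}$. As $j\to\infty$, uniformly in $z$, the measure of $A(z,t)$ tends to $1$ for $\Theta_j^t(z,\cdot)$, and to $0$ for $\Theta_j^{t'}(z,\cdot)$ and for the uniform probability.
\end{enumerate}

\section{Technical results}\label{sec:technical}

\subsection{A Gowers--Maurey sum.}
Let $\Gamma$ be the disjoint union of nonempty finite sets $\Gamma_j$, $j\ge1$. Let $Y_j$ be $\R^{\Gamma_j}$ with a lattice norm, and put $Y_j=0$ for $j\le0$. Let $\cS$ be a semigroup of linear maps on $c_{00}(\Gamma)$ containing the multipliers. We assume that each $S\in\cS$ has a \emph{degree} $d\in\mathbb Z$ such that $S$ maps each $Y_j$ contractively into $Y_{j+d}$, and that
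\begin{equation}\label{eq:degree}
\norm{S|_{Y_j}}\le2^{-\max(j,j+d)}\quad\text{if }|d|\ge2.
\end{equation}
The next result follows the method of \cite{GM1,GM2}, with the coding of \cite{MR} and a mixed Tsirelson norm \cite{AD}. We need a particular form of it, so we give the proof.

\begin{proposition}\label{prop:GM}
There is a reflexive space $X$ in which the unit vectors of $c_{00}(\Gamma)$ form a $1$-unconditional basis, each $Y_j$ keeps its norm, and each $S\in\cS$ is a contraction, such that every bounded operator $T$ on $X$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $j_k\to\infty$, and $x_k\in Y_{j_k}$ and $y_k\in X^*$ are bounded sequences, then
\[
\limsup_k|y_k(Tx_k)|\le\norm T\limsup_k\sup_{S\in\cS}|y_k(Sx_k)|.
\]
\item If $T^2=T$ and $\norm{T|_{Y_j}}\to0$, then $T$ has finite rank.
\end{enumerate}
\end{proposition}

\begin{proof}
Blocks and ranges refer to the decomposition $(Y_j)$. Put $n_0=2$ and, for $i\ge1$,
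\[
m_i=2^{2^i},\qquad s_i=n_{i-1}^{2^i},\qquad n_i=10m_i^{i+2}s_i.
\]
Fix an injection $\sigma$ which assigns a multiple of $4$ larger than $i_t$ to each finite sequence $(f_1,i_1,\dots,f_t,i_t)$ of rational elements of $c_{00}(\Gamma)$ and positive integers. Let $\cW$ be the smallest convex set containing the following functionals.
\begin{itemize}[label=--]
\item The \emph{ground} functionals, that is, the elements of $\bigcup_jB_{Y_j^*}$.
\item For even $i$, the functionals $m_i^{-1}\sum_tf_t$, where the $f_t$ are at most $n_i$ successive elements of $\cW$. These have \emph{index} $i$.
\item For odd $i$, the functionals $S^*(m_i^{-1}\sum_{t\le n_i}f_t)$, also of index $i$, where $S\in\cS$ and $(f_t,i_t)_{t\le n_i}$ is \emph{special}. This means that the $f_t\in\cW$ are successive and rational, $f_t$ has index $i_t$, $i_1\equiv2\pmod4$, $m_{i_1}\ge3n_i^2$, and $i_{t+1}=\sigma(f_1,i_1,\dots,f_t,i_t)$.
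\end{itemize}
Let $X$ be the completion of $c_{00}(\Gamma)$ under $\norm x=\sup_{f\in\cW}|f(x)|$. By induction, each $S^*$ preserves $\cW$ and the indices, and each element of $\cW$ has norm at most one on every $Y_j$. This gives the assertions about the basis, $Y_j$ and $\cS$.

\smallskip\noindent\emph{The basic estimate.}
Let $x_1,\dots,x_{n_i}$ be successive vectors of norm at most $3$, and let $0\le\beta\le3$. Suppose that, for every set $I$, the quantity $|g(\sum_{k\in I}x_k)|$ is at most $\beta|I|+5$ if $g$ has index $i$, and at most $3|I|/m_i^2+5$ if $g$ is ground or has index larger than $i$. Then $x=\sum_kx_k$ satisfies
\begin{equation}\label{eq:basic}
|f(x)|\le n_i(c\beta+4/m_i^2)\qquad(f\in\cW),
\end{equation}
where $c=1$ in general, and $c=1/m_h$ if $f$ has index $h<i$.

Indeed, every element of $\cW$ is a convex combination of ground or indexed functionals with no larger support. Keep the component which is largest in modulus on $x$, expand it if its index is less than $i$, and repeat to depth $2^i$. We obtain $|f(x)|\le\sum_tc_t|g_t(x)|$ with at most $s_i$ successive $g_t\in\cW$ and $c_t\le c$. For each $t$, either $c_t\le m_i^{-2}$, or $g_t$ is ground, or it has index at least $i$. Let $I_t$ consist of those $k$ for which the ranges of $x_k$ and $g_t$ meet. The $t$-th term is at most $(c\beta+3/m_i^2)|I_t|+5$, and $\sum_t|I_t|\le n_i+s_i$. This proves \eqref{eq:basic}.

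\smallskip\noindent\emph{Rapid sequences.}
Call a block sequence $(x_k)$ in $B_X$ \emph{rapid} if for each $h$ and all large $k$ we have $|g(x_k)|\le2/m_h$ for every $g$ of index $h$. Successive vectors $x_k\in B_{Y_{j_k}}$ form a rapid sequence, and applying multipliers preserves rapidity.

For a fixed $x\in c_{00}(\Gamma)$, the values on $x$ of the functionals of index $h$ tend uniformly to zero as $h\to\infty$. Hence, given $i$, we can choose $n_i$ terms from any subsequence of a rapid sequence so that every $g$ of index $i$ is bounded by $2/m_i$ on all of them, and every $g$ of larger index is bounded by $2/m_i^2$ on all but at most one. Let $z$ be $m_i/n_i$ times their sum; we call it an \emph{$i$-average}. From this choice and \eqref{eq:basic},
\begin{equation}\label{eq:average}
\norm z\le3,\qquad |g(z)|\le3/m_{\min(h,i)}\quad\text{if $g$ has index $h\ne i$}.
\end{equation}
In particular, rapid sequences are weakly null.

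Every block subspace contains, for each $N\ge2$, a mean of $N$ successive vectors of $B_X$ with norm at least $1/2$. Otherwise, sums of $N^q$ successive unit vectors in it would have norm at most $(N/2)^q$. But they have norm at least $N^q/m_i$ when $i$ is even and $N^q\le n_i$, which is a contradiction for large $i$ and maximal $q$. On such a mean, a functional of index $h$ is at most $(N+n_h)/(Nm_h)$. Thus every block subspace contains a seminormalized rapid sequence, and $X$ does not contain $\ell_1$. The lower estimate just used excludes $c_0$. By James' theorem $X$ is reflexive.

\smallskip\noindent\emph{Proof of \textup{(a)}.}
We prove the inequality for all rapid sequences. Suppose that $\norm{y_k}\le1$, $y_k(Tx_k)>\delta>0$ and $\sup_S|y_k(Sx_k)|<\varepsilon\le2$ for all $k$. We must show that $\delta\le\varepsilon\norm T$.

Applying a multiplier to $y_k$ does not increase the last supremum, and $(Tx_k)$ is weakly null. After passing to a subsequence, truncating and slightly shrinking coordinates, we may therefore assume that the $y_k$ are successive rational elements of $\cW$. By a gliding hump and \eqref{eq:degree}, we may also assume that
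\begin{equation}\label{eq:cross}
\sum_{k\ne k'}\Bigl(|y_k(Tx_{k'})|+\sup_S|y_k(Sx_{k'})|\Bigr)\le1.
\end{equation}
Fix an odd $i$. Choose recursively successive $i_t$-averages $z_t=(m_{i_t}/n_{i_t})\sum_{k\in F_t}x_k$, $t\le n_i$, such that the functionals $f_t=m_{i_t}^{-1}\sum_{k\in F_t}y_k$ give a special sequence $(f_t,i_t)$.

Let $g=S^*(m_i^{-1}\sum_ug_u)$ come from a special sequence $(g_u,h_u)$, and let $t_0$ be the first place where the two sequences differ, with $t_0=n_i+1$ if they agree. By \eqref{eq:cross},
\[
\Bigl|\sum_{u<t_0}g_u\Bigl(S\sum_{t\in I}z_t\Bigr)\Bigr|\le\varepsilon|I|+1.
\]
Since $\sigma$ is injective, at most one pair $(u,t)$ with $u\ge t_0$ has $h_u=i_t$. So \eqref{eq:average} gives $\sum_{u\ge t_0}\sum_t|g_u(Sz_t)|\le4$. A ground functional, or one of index larger than $i$, is bounded by $3/m_i^2$ on all but at most one of the $z_t$. Thus \eqref{eq:basic} applies to $(z_t)$ with $\beta=\varepsilon/m_i$. Evaluating $m_i^{-1}\sum_tf_t$ at $T\sum_tz_t$, we get
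\[
\frac{n_i\delta-1}{m_i}\le\norm T\,n_i\Bigl(\frac\varepsilon{m_i}+\frac4{m_i^2}\Bigr).
\]
Now let $i\to\infty$.

\smallskip\noindent\emph{Proof of \textup{(b)}.}
The tridiagonal part $T_3$ of $T$ with respect to $(Y_j)$ is bounded, by unconditionality. We claim that $(T-T_3)x_k\to0$ for every rapid sequence. We may assume that the $x_k$ are supported on those $\Gamma_j$ with $j$ in one residue class modulo $3$. Group the $\Gamma_j$ into triples centred at these indices. If $F_k$ is any union of triples, then $\one_{F_k^c}T\one_{F_k}x_k\to0$ by \eqref{eq:degree} and the inequality just proved. The claim follows from \eqref{eq:decouple}. Hence $T-T_3$ is strictly singular.

Delete finitely many rows and columns of $T_3$ to get an operator $T'$ of norm at most $1/4$ on $Y_\infty=(\bigoplus_jY_j)_{\ell_\infty}\supseteq X$, and complexify. If $|\lambda|>1/4$ and $\lambda\ne1$, then $\lambda-T'$ is injective. It is also Fredholm of index zero on $X$, as $\lambda-T$ is invertible. So it is invertible on $X$, and its inverse is the restriction of the resolvent on $Y_\infty$. That resolvent is holomorphic at $1$. Therefore the Riesz projection of $T'$ at $1$ vanishes, and $I-T'$ is invertible on $X$. It follows that $I-T$ is Fredholm, so $T$ has finite rank.
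\end{proof}

We shall often use (a) in the following form: for any sets $F_k\subseteq\Gamma$,
\begin{equation}\label{eq:GM}
\limsup_k\norm{\one_{F_k}Tx_k}\le\norm T\limsup_k\sup_{S\in\cS}\norm{\one_{F_k}Sx_k}.
\end{equation}

\subsection{An idempotent which does not split.}

\begin{lemma}\label{lem:bundle}
Let $\Pi_0$ be an orthogonal projection of even rank $N\ge2$ on a Euclidean space, and let $K\ge1$. Extend $\Pi_0$ by zero on a Euclidean summand of sufficiently large dimension. Then there are $d,n$ and an idempotent power series $\Pi$ in $d$ variables, with real coefficients, constant term $\Pi_0$ and norm at most $2$ on $\mathbb D^d$, with the following property. If $F$ is a power series with real coefficients and $A=F^{[n]}$ satisfies
\[
A^2=A=A\Pi^{[n]}=\Pi^{[n]}A,\qquad\norm A\le K,
\]
then $F_0=0$ or $F_0=\Pi_0$.
\end{lemma}

\begin{proof}
Take $d=3N$. Then $\binom dp+\binom d{N-p}<\binom dN$ for $0<p<N$. So the wedge products of two forms of positive degree make up a semialgebraic cone of positive codimension in $\bigwedge^N\R^d$. Choose an integral form $\omega$ outside this cone, and regard it as a cohomology class of the torus $\mathbb T^d$.

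Some nonzero multiple $c\omega$ is the Euler class of an oriented real vector bundle of rank $N$ on $\mathbb T^d$. To see this, recall that the Chern classes give a rational equivalence $BU(N/2)\to\prod_{i\le N/2}K(\mathbb Z,2i)$. The successive obstructions to lifting the map $(0,\dots,0,\omega)$ thus lie in cohomology groups of $\mathbb T^d$ of positive degree with finite coefficients. Multiplication by an integer $b$ on $\mathbb T^d$ acts as $b^q$ in degree $q$. Precomposing with such maps removes the finitely many obstructions in turn, and we take the real bundle underlying the resulting complex one.

Represent this bundle by a continuous periodic map $\Phi$ from $\R^d$ to the orthogonal projections of a Euclidean space. By trigonometric approximation and the spectral theorem we may take $\Phi$ real analytic. After a rotation, $\Phi(0)=\Pi_0$. For a thin horizontal strip $U\supset\R$, the map $\Phi$ extends to a holomorphic idempotent of norm at most $2$ on $U^d$. Let $\psi\colon\mathbb D\to U$ be conformal, with $\psi(0)=0$ and $\psi((-1,1))=\R$. Define $\Pi(\lambda)=\Phi(\psi(\lambda_1),\dots,\psi(\lambda_d))$.

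Suppose that no $n$ works. Taking limits of coefficients, we find a bounded holomorphic idempotent $F=F\Pi=\Pi F$ with real coefficients and of rank $p$, where $0<p<N$. Transport it to $U^d$. By Cauchy's estimates, its restriction $f$ to $\R^d$ has bounded derivatives of every order. The same holds for $f(f+f^*-I)^{-1}$, the orthogonal projection onto the range of $f$, because $(f+f^*-I)^2\ge I$. Hence the bundle $E=\operatorname{ran}\Phi$ over $\R^d$ is an orthogonal sum $E_1\oplus E_2$ of nonzero subbundles whose projections have bounded derivatives.

Orient $E_1$ and $E_2$ compatibly with $E$. Let $\chi,\chi_1,\chi_2$ be the Euler forms of the three induced connections; the Euler form is zero in odd rank. They are bounded and closed. The Chern--Weil transgression formula, applied to the connection of $E$ and the direct sum connection, gives
\[
\chi-\chi_1\wedge\chi_2=d\zeta.
\]
Here $\zeta$ is bounded, being given by a polynomial in the difference of the connections and the curvatures along the segment joining them.

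Now evaluate the coefficients of all these forms at $Lx$ and let $L\to\infty$. In the weak$^*$ topology of $L_\infty$, the periodic form $\chi$ tends to its mean $c\omega$, and $d\zeta$ tends to zero. Along a subsequence $\chi_1$ and $\chi_2$ have limits $\chi_1'$ and $\chi_2'$. The wedge product of bounded closed forms is weak$^*$ sequentially continuous \cite{RRT}: locally the first factors have primitives converging in $L_2$, and one integrates by parts. Thus $c\omega=\chi_1'(x)\wedge\chi_2'(x)$ for almost every $x$, contrary to the choice of $\omega$.
\end{proof}

\subsection{Sparse families.}
The last tool is a version of a theorem of Erd\H os and Hajnal \cite{EH}.

\begin{lemma}\label{lem:sparse}
Let $G$ be a finite set, $g\ge2$ an integer and $\delta>0$. There are a finite set $V$ and a family $\cH$ of injections $e\colon G\times\{0,1\}\to V$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
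\item For $e\in\cH$, join two points of $V$ if both lie in the range of one map $e'\in\cH\setminus\{e\}$, and let $\dist_e$ be the graph distance. Distinct points in the range of $e$ are at distance at least $g$.
\item If $V_0,V_1\subseteq V$ have density at least $\delta$, then some $e\in\cH$ maps $G\times\{0\}$ into $V_0$ and $G\times\{1\}$ into $V_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=|V|$ be large and choose $\lceil v^{1+1/(2g)}\rceil$ maps independently and uniformly. By Chernoff's inequality and a union bound over at most $4^v$ pairs, with probability tending to one every pair $V_0,V_1$ in (ii) is served by at least $v$ maps. A cycle of length $c$ consists of $c$ distinct points and $c$ of the maps, the $i$-th of which covers the $i$-th point and its cyclic successor. The expected number of such cycles is $O(v^{c/(2g)})$, and that of noninjective maps is $O(v^{1/(2g)})$. So, with high probability, deleting fewer than $v$ maps removes all noninjective maps and all cycles with $2\le c\le g$.
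\end{proof}

\section{The construction}\label{sec:construction}

\subsection{Notation and setup.}
The construction has stages $j=1,2,\dots$. For each $j$ we choose the following data, in this order, and omit $j$ from the notation.

\smallskip\noindent\emph{The fibre.}
Let $H_0=\bigoplus_{r=1}^jL_2(C_j^r)$. Let $P_0$ act on the $r$-th summand as $\E_{r-1}-\E_{r-2}$, where $\E_i$ is conditional expectation on the first $i$ variables and $\E_{-1}=0$. Apply Lemma \ref{lem:bundle} to $P_0\oplus P_0$ with $K=j$. We get $d$, $n$ and $\Pi$, with coefficients acting on $H\oplus H$, where $H=H_0\oplus\R^s$ for some $s$. Put $\Lambda=\Lambda_n$ and $\tau=1/(jn^d(dn+j))$.

\smallskip\noindent\emph{Boxes.}
Put $q=2dn+1$. The \emph{shift graph} has as vertices the increasing $q$-tuples from a finite interval of integers, with arrows $(x_1,\dots,x_q)\to(x_2,\dots,x_{q+1})$. Let $G$ be the Cartesian product of $d$ copies of it, so that an arrow changes one of the $d$ components.

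Given $d$ increasing sequences of length $q+n-1$, define $\iota\colon\Lambda\to G$ by letting the $i$-th component of $\iota(\alpha)$ consist of the terms $\alpha_i+1,\dots,\alpha_i+q$ of the $i$-th sequence. We call $\iota$, or its range, a \emph{box}. In the shift graph, a path of length less than $q$ is determined by its ends. Hence
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} a directed path between two points of a box, with fewer than $q$ arrows in each direction, stays in the box.
\end{enumerate}
Partition the ball of radius $j$ in the space of operators on $\ell_2(\Lambda;H\oplus H)$ into finitely many sets of diameter at most $\tau$, called colours. We take the interval of integers so long that, by the product Ramsey theorem, every colouring of the boxes is constant on the boxes drawn from some $d$ sets of size $q+n$. Thus, writing $\mathbf e_i$ for the unit vectors of $\mathbb Z^d$,
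\begin{enumerate}[label=(B\arabic*),start=2]
\item\label{B2} for every colouring there are boxes $\iota,\iota_1,\dots,\iota_d$ of the same colour such that $\iota_i(\alpha)=\iota(\alpha+\mathbf e_i)$ whenever $\alpha,\alpha+\mathbf e_i\in\Lambda$.
\end{enumerate}
Apply Lemma \ref{lem:sparse} to $G$, with $g=2dn$ and $\delta=1/j$, to get $V$ and $\cH$.

\smallskip\noindent\emph{Types and heights.}
A \emph{type} is a triple $a=(e,\iota,i)$, where $e\in\cH$, $\iota$ is a box and $0\le i\le d$. We also number the types as $a=1,\dots,a_*$, and we put $\alpha_0=0$ for $\alpha\in\Lambda$.

Given a type, define $h(\iota(\alpha))=|\alpha|$. For $g\in G$ outside the box, let $h(g)$ be the minimum of $dn$ and half the directed distance from the box to $g$. If there is an arrow from such a $g$ into the box, then $h(g)=dn$ by \ref{B1}. So $h$ increases by $1$ along the arrows inside the box, and by at most $1/2$ along all other arrows. For $v\in V$ put
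\[
h(v)=\min\Bigl\{dn,\ \min_{g\in G,\ \epsilon=0,1}\bigl(h(g)+\tfrac12\dist_e(e(g,\epsilon),v)\bigr)\Bigr\}.
\]
By Lemma \ref{lem:sparse}(i), $h(e(g,\epsilon))=h(g)$. On the range of each $e'\ne e$, the function $h$ varies by at most $1/2$.

\smallskip\noindent\emph{Numerical parameters.}
Choose $0<\eta<1$ so small that \eqref{eq:eta} below holds; this condition involves only the data chosen so far. Take an integer $W\ge2$ such that each of the norms
\begin{equation}\label{eq:testnorm}
\Bigl(\sum_{\alpha\in\Lambda}\bigl(\eta^{-|\alpha|}\tau^{\alpha_i}\norm{x_\alpha}_{H\oplus H}\bigr)^2\Bigr)^{1/2}\qquad(0\le i\le d)
\end{equation}
lies between $W^{-1}\norm x_\infty$ and $W\norm x_\infty$. Finally choose integers
\[
N_a=(jW^2)^{2a},\qquad \ell\ \text{ with }\ 2^\ell\ge2^{j+1}W^2N_{a_*},\qquad m=j\ell^2W^2.
\]

\subsection{The main construction.}
We divide the positive integers, called \emph{levels}, into consecutive intervals, one for each stage. Stage $j$ consists of $ja_*N_{a_*}$ consecutive \emph{zones}. A zone is an interval $[k-2\ell,k+j+2\ell+1]$. Its level $k$ is \emph{marked}, and its \emph{core} is $[k-\ell,k+j+\ell+1]$.

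For $k$ in stage $j$, let $B_k=C_j\times\{1,\dots,m\}\times V$ if $k$ is marked, and $B_k=C_j$ otherwise. The sets $\Omega_k=B_1\times\dots\times B_k$ are the levels of a tree. We write $|\omega|=k$ for $\omega\in\Omega_k$, and say that the proper extensions of $\omega$ lie \emph{below} it. For marked $k$ we add $s$ auxiliary points below each $u\in\Omega_k$, and count them in level $k+1$. The functions on the points below $u$ in levels $k+1,\dots,k+j$ then form a copy $H_u$ of $H$. Let $\Gamma$ consist of all nodes and auxiliary points, and $\Gamma_j$ of those in stage $j$.

\smallskip\noindent\emph{The matrix $P$.}
Regard functions on $\Omega_k$ as functions on $\prod_iB_i$. For $k$ in stage $j$, let $M_k$ leave the first $k-1$ variables alone, apply $\Theta_j$ in the factor $C_j$ of $B_k$, and average over the other factors of $B_k$ and all later variables. Put $M_0=0$. Then
\begin{equation}\label{eq:nested}
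M_iM_k=M_kM_i=M_i\qquad(i<k).
\end{equation}
Let $\varphi(t)=3t^2-2t^3$ and
\[
U_k=M_k-M_{k-1},\qquad U_k'=3M_k-2M_k^2+M_{k-1}-2M_{k-1}^2.
\]
Define $P$ by the blocks $P_{kl}=U_kU_l'\colon\R^{\Omega_l}\to\R^{\Omega_k}$, and let it vanish on the auxiliary points. By \eqref{eq:nested}, the only nonzero blocks are
\begin{equation}\label{eq:blocks}
\begin{gathered}
P_{kk}=\varphi(M_k)-\varphi(M_{k-1}),\\
P_{k,k+1}=M_k+M_k^2-2M_k^3,\qquad P_{k+1,k}=3M_k-5M_k^2+2M_k^3.
\end{gathered}
\end{equation}
Since $\sum_{l\le L}U_l'U_l=\varphi(M_L)$, we have $P^2=P$. Also $\norm P_\infty\le24$, where $\norm\cdot_\infty$ denotes the operator norm on $\ell_\infty(\Gamma)$.

\smallskip\noindent\emph{The matrix $\Delta$.}
Let $k$ be a marked level of stage $j$. Enumerate $\Omega_{k-1}\times C_j\times\{1,\dots,m\}$ as $p=1,\dots,p_k$, so that the nodes of $\Omega_k$ are the pairs $(p,v)$ with $v\in V$. For $p<p_k$, $e\in\cH$ and $g\in G$, the \emph{site} $(p,e,g)$ is
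\[
H_{(p,e(g,0))}\oplus H_{(p+1,e(g,1))}=H\oplus H.
\]
Suppose that $\alpha\in\Lambda\setminus\{0\}$, and that some directed path from $g$ to $g'$ has $\alpha_i$ arrows in direction $i$ for every $i$. Consider the map $\eta^{|\alpha|}\Pi_\alpha$ from the site $(p,e,g)$ to the site $(p,e,g')$. Let $\Delta_k$ be the sum of these maps over all such $(p,e,g,g',\alpha)$, and let $\Delta=\sum_k\Delta_k$.

For a type $a=(e,\iota,i)$, let $\Delta_k^a$ be the sum of those terms which use this $e$ and have both $g$ and $g'$ in the box $\iota$. Give $v\in V$ the weight $w(v)=\eta^{-h(v)}$, multiplied by $\tau^{\alpha_i}$ when $v=e(\iota(\alpha),\epsilon)$. Let $\mathfrak h_{k,a}$ be the space of vectors supported on the levels $k+1,\dots,k+j+\ell+1$, with the Euclidean norm
\[
\Bigl(\sum_{(p,v)\in\Omega_k}w(v)^2\norm{x_{(p,v)}}^2\Bigr)^{1/2}.
\]
Here $x_u$ is the part of $x$ below $u$, measured in $\bigoplus_rL_2(C_j^r)\oplus\R^s$.

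By the properties of $h$, each term of $\Delta_k-\Delta_k^a$ has norm $O(\eta^{1/2})$ on $\mathfrak h_{k,a}$. The implied constant, and the number of terms involving a given $H_u$, are bounded in terms of the data preceding $\eta$. So we can indeed choose $\eta$ such that
\begin{equation}\label{eq:eta}
\norm{\Delta_k}_\infty\le10^{-4}/j,\qquad\norm{\Delta_k-\Delta_k^a}_{\mathfrak h_{k,a}}\le1/j\quad\text{for every type }a.
\end{equation}

\subsection{The norm and the projection.}
Put
\[
R=P+\Delta,\qquad D=R^2-R=P\Delta+\Delta P+\Delta^2-\Delta.
\]
Write $R=R_{-1}+R_0+R_1$, where $R_\epsilon$ maps each stage $j$ into stage $j+\epsilon$. The \emph{generators} are $R_{-1}/100$, $R_0/100$, $R_1/100$ and $8D$. Each has $\norm\cdot_\infty\le1/4$. A \emph{word} $S$ is a product of generators and multipliers, and its length $|S|$ is the number of generators in it. Note that $\Delta$ and $D$ act within the intervals $[k,k+j+1]$ with $k$ marked. Elsewhere a generator changes the level by at most one.

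A \emph{test} is a triple $\pi=(k,p,a)$, where $k$ is marked, $p<p_k$, and $a=(e,\iota,i)$ is a type of the stage of $k$. Let $\one_\pi$ be the projection onto the sites $(p,e,\iota(\alpha))$, $\alpha\in\Lambda$, and let $|x|_\pi$ be the norm \eqref{eq:testnorm} of $\one_\pi x$. For $x\in c_{00}(\Gamma)$ define
\[
[x]_{k,a}=\sup_{p,S}2^{|S|}|Sx|_{(k,p,a)},\qquad
\norm x_0=\max\Bigl\{\norm x_\infty,\ \sup N_a^{-1/2}\sum_{k\in\cK}[x]_{k,a}\Bigr\}.
\]
The last supremum is over all stages, all types $a$ of the stage, and all sets $\cK$ of at most $N_a$ marked levels of the stage. This is a lattice norm, and
\begin{equation}\label{eq:damp}
[Sx]_{k,a}\le2^{-|S|}[x]_{k,a},\qquad\norm{Sx}_0\le2^{-|S|}\norm x_0.
\end{equation}
A word needs length at least $\ell$ to reach a test from outside its core. Hence
\begin{equation}\label{eq:core}
[x]_{k,a}\le W\norm x_\infty,\quad\text{and}\quad[x]_{k,a}\le2^{-\ell}W\norm x_\infty\ \text{ if $x$ vanishes on the core of $k$}.
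\end{equation}
By the choice of $N_a$ and $\ell$, it follows that
\begin{equation}\label{eq:sup}
\norm x_0=\norm x_\infty\quad\text{if the support of $x$ meets at most one core}.
\end{equation}

Let $Y_j=(\R^{\Gamma_j},\norm\cdot_0)$ and let $\cS$ be the semigroup of words. A word which crosses the whole of stage $j$ has length at least $\ell\ge j+1$, so \eqref{eq:degree} holds. We let $X$ be the space given by Proposition \ref{prop:GM}. On $X$ the operator $R$ is bounded and $\norm D\le1/8$. Subsection \ref{sub:idem} gives a projection
\[
\widehat R=R+BD,
\]
with $B$ bounded on $X$. We define $Z=\widehat RX$.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

Throughout, $o(1)$ denotes a quantity which tends to zero as the stage $j$ tends to infinity, uniformly in all choices made within the stage.

\subsection{Operators on tests.}
The weights in \eqref{eq:testnorm} identify the range of $\one_\pi$ isometrically with $\ell_2(\Lambda;H\oplus H)$. For an operator $T$ on $X$, let $T_\pi$ be the matrix of $\one_\pi T\one_\pi$ under this identification. Explicitly, if $\pi=(k,p,(e,\iota,i))$, then
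\begin{equation}\label{eq:matrix}
T_\pi(\beta,\alpha)=\eta^{|\alpha|-|\beta|}\,\tau^{\beta_i-\alpha_i}\,T\bigl((p,e,\iota(\beta)),(p,e,\iota(\alpha))\bigr),
\end{equation}
where the last factor is the block of $T$ between the two sites.

\begin{lemma}\label{lem:invariant}
Let $\pi=(k,p,a)$ be a test, and let $x=\one_\pi x$ with $|x|_\pi\le1$. Then, uniformly over all words $S$,
\[
[x]_{k,a}\le1+o(1),\qquad[(I-\one_\pi)Sx]_{k,a}=o(1).
\]
If $a=(e,\iota,0)$, then $\norm{R_\pi-\Pi^{[n]}}=o(1)$ and $\norm{D_\pi}=o(1)$.
\end{lemma}

\begin{proof}
Words longer than $\ell$ contribute at most $2^{-\ell}W^2=o(1)$. The others keep $x$ inside the core, where $R_{\pm1}$ vanish.

Let $P^\flat$ be the operator on $\mathfrak h_{k,a}$ obtained from \eqref{eq:blocks} by deleting the terms containing $M_k$. Define $R^\flat$, $D^\flat$ and $S^\flat$ by using $P^\flat$ in place of $P$. Each generator so modified changes the index $p$ by at most two. So the vectors obtained from $x$ by at most $\ell$ of them lie below $O(\ell)$ values of $p$. On such vectors $P-P^\flat$ has supremum norm $O(\ell/m)$, because $M_k$ averages over $\{1,\dots,m\}$. Replacing one generator at a time, we get
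\begin{equation}\label{eq:flat}
2^{|S|}|Sx-S^\flat x|_{(k,p',a)}=O(\ell^2W^2/m)=o(1)\qquad(|S|\le\ell,\ p'<p_k).
\end{equation}

Extend $P_0$ to $\mathfrak h_{k,a}$ by using the formula $\E_{r-1}-\E_{r-2}$ at depth $r$ below each $u\in\Omega_k$. The off-diagonal polynomials in \eqref{eq:blocks} vanish at $0$ and $1$. So \ref{N1} gives $\norm{P^\flat-P_0}=O(\rho_j)$ on $\mathfrak h_{k,a}$. By \eqref{eq:eta}, $R^\flat$ is within $o(1)$ of $\overline R=P_0+\Delta_k^a$.

The operator $\overline R$ commutes with each $\one_{(k,p',a)}$. By \ref{B1}, its matrix on each of these tests is $\Pi^{[n]}$, with $\lambda_i$ replaced by $\tau\lambda_i$ in $\Pi$ if $i\ne0$. On the remaining coordinates it equals $P_0$. So $\overline R$ is an idempotent of norm at most $2$, and
\[
D^\flat=P_0\Delta_k^a+\Delta_k^aP_0+(\Delta_k^a)^2-\Delta_k^a+o(1)=o(1).
\]
With \eqref{eq:flat}, this proves the last assertion.

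It also follows that twice each modified generator is within $o(1)$ of an operator of norm at most $1/4$ commuting with $\one_\pi$. Making these replacements in $2^{|S|}S^\flat$ gives a contraction which commutes with $\one_\pi$, with an error of at most $|S|2^{1-|S|}o(1)=o(1)$. This contraction annihilates $x$ if the word contains the multiplier $I-\one_\pi$. Since each $|\cdot|_{(k,p',a)}$ is dominated by the norm of $\mathfrak h_{k,a}$, the first two assertions follow from \eqref{eq:flat}.
\end{proof}

\begin{proposition}\label{prop:tests}
Let $\mathcal T$ be a finite set of bounded operators on $X$. Every sufficiently late stage has a marked level $k$ such that, for all tests $\pi$ at level $k$ and all $T,T'\in\mathcal T$,
\[
\norm{T_\pi}\le2\norm T,\qquad\norm{(T'T)_\pi-T'_\pi T_\pi}=o(1).
\]
\end{proposition}

\begin{proof}
Fix a type $a$ of stage $j$, a set $\cK$ of at most $N_a$ marked levels of this stage, and tests $\pi_k$ of type $a$ at the levels $k\in\cK$. Take vectors $x_k$ and functionals $y_k$ supported on $\pi_k$, of norm at most one for $|\cdot|_{\pi_k}$ and its dual. Put
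\[
x=N_a^{-1/2}\sum_{k\in\cK}x_k,\qquad y=N_a^{-1/2}\sum_{k\in\cK}y_k.
\]
Then $\norm y\le1$ and $\norm x_\infty\le1/j$. By \eqref{eq:core}, the terms of $\norm x_0$ belonging to other stages are $o(1)$. Those belonging to a type $b\ne a$ of stage $j$ are at most
\[
W^2\frac{\min(N_a,N_b)}{\sqrt{N_aN_b}}+o(1)=o(1).
\]
Let $F$ be the set of coordinates outside all the $\pi_k$. By \eqref{eq:damp}, the same bounds hold for $\one_FSx$. For the type $a$ we use Lemma \ref{lem:invariant} and \eqref{eq:core}. We conclude that $\norm x\le1+o(1)$ and $\sup_S\norm{\one_FSx}=o(1)$. So $\norm{\one_FTx}=o(1)$ by \eqref{eq:GM}. This applies equally to every subset of $\cK$, and therefore \eqref{eq:decouple} gives
\[
\Bigl\lVert Tx-\sum_{k\in\cK}\one_{\pi_k}T\one_{\pi_k}x\Bigr\rVert=o(1).
\]
Now multiply $x_k$ and $y_k$ by a common random sign, independently for each $k$, and average. We get
\[
\frac1{N_a}\sum_{k\in\cK}y_k(Tx_k)\le(1+o(1))\norm T,\qquad
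\frac1{N_a}\sum_{k\in\cK}y_k\bigl(T'(I-\one_{\pi_k})Tx_k\bigr)\le\varepsilon_j,
\]
where $\varepsilon_j\to0$ depends only on $\mathcal T$. Hence, for large $j$ and given $a,T,T'$, each of the two required inequalities, with $\varepsilon_j$ in the second, fails at fewer than $N_a$ levels. This excludes at most $2|\mathcal T|^2a_*N_{a_*}$ of the $ja_*N_{a_*}$ marked levels.
\end{proof}

\subsection{Operators on neighbouring levels.}
Let $T$ be bounded on $X$ and fix $r$. Distances below are measured in levels.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Let $\norm{x_\nu}_\infty\le1$, with $x_\nu$ supported on an interval of levels which has bounded length and tends to infinity. The part of $Tx_\nu$ at distance at least $r$ from this interval has norm at most $2^{1-r}\norm T+o(1)$.
\item\label{L2} If $x\in B_{Y_j}$ vanishes at distance less than $r$ from $\gamma\in\Gamma$, then $|Tx(\gamma)|\le2^{-r}\norm T+o(1)$.
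\end{enumerate}
Both follow from \eqref{eq:GM}, after splitting $x_\nu$ between at most two stages. Indeed, words of length at least $r$ are controlled by \eqref{eq:damp}. A shorter word can cover distance $r$ only by using $\Delta$, so its contribution has supremum norm $o(1)$. In \ref{L1} this contribution meets at most one core, and \eqref{eq:sup} applies.

Fix levels $k_\nu\to\infty$ and a free ultrafilter $\cU$. For $i\in\mathbb Z$, let $\cE_i$ be the ultraproduct of the $\ell_\infty$-spaces over the levels $k_\nu+i$. The $c_0$-sum $\cE$ of the $\cE_i$ is a $C_0$-space, so we regard its functionals as measures. By \eqref{eq:sup} and \ref{L1}, each $T$ induces an operator $T^\cU$ on $\cE$ of norm at most $2\norm T$, and $T\mapsto T^\cU$ is multiplicative. By \eqref{eq:eta}, $D^\cU=0$. So $\widehat R^\cU=R^\cU$ is the operator $P^\cU$ given by the blocks \eqref{eq:blocks}. When working in $\cE$ we write $M_i$ for the operator induced by $(M_{k_\nu+i})_\nu$.

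In this subsection and the next, $Q$ is a projection on $X$ with $Q=Q\widehat R=\widehat RQ$. Then $Q^\cU=P^\cU Q^\cU P^\cU$, so the auxiliary points can be ignored. Let $x\in\cE_{i'}$, and let $y$ be a measure on the relative level $i''$ given by a bounded sequence of elements of $\ell_1(\Omega_{k_\nu+i''})$. For every $\varepsilon>0$ we have
\begin{equation}\label{eq:dom}
|y(Q^\cU x)|\le\varepsilon\norm x\norm y+C\sum_{(i,t)\in J}|y|\bigl(M_i^t|x|\bigr),
\end{equation}
where $J$ is a finite set of pairs with $i\le\min(i',i'')$ and $t\ge1$, and $C,J$ do not depend on $x,y$. Indeed, Proposition \ref{prop:GM}(a) bounds the left side by $2\norm Q\lim_\cU\sup_S|y_\nu(PSPx_\nu)|$. Long words give the first term. For each of the other words, $PSP$ is dominated entrywise by $|P|^{|S|+2}$, up to $o(1)$ in the supremum operator norm. Now use \eqref{eq:nested} and \eqref{eq:blocks}.

\subsection{Summands persist along the tree.}
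For a node $\omega$ and $r\ge1$, define
\[
\mu_r(\omega)=\mu^Q_r(\omega)=\sum_{l,l'=1}^r\ \sup_x\ \E_\gamma|Qx(\gamma)|.
\]
Here $x$ is supported on the nodes of $\Omega_{|\omega|+l}$ below $\omega$, with $\norm x_\infty\le1$, and $\gamma$ is a uniformly random node of $\Omega_{|\omega|+l'}$ below $\omega$. We have $\mu_r\le r^2\norm Q$. Adding vectors below different nodes with random signs shows that
\begin{equation}\label{eq:mean}
\mu_{r+l}(\omega)\ge\E_{\omega'}\,\mu_r(\omega'),
\end{equation}
where $\omega'$ is a uniformly random extension of $\omega$ to any fixed level in $[|\omega|,|\omega|+l]$. We write $M_i^t\mu_r$ for the result of applying $M_i^t$ to $\mu_r|_{\Omega_i}$.

\begin{lemma}\label{lem:lowest}
For $c>0$ and $l\ge1$ there are $\delta>0$ and $r$ such that the following holds for all large $k$. Let $\gamma\in\Omega_k$, and suppose that $|Qx(\gamma)|\ge c$ for some $x$ with $\norm x_\infty\le1$ supported within distance $l$ of $\gamma$. Then
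\[
(M_i^t\mu_r)(\gamma)\ge\delta\quad\text{for some }k-r\le i\le k\text{ and }1\le t\le r.
\]
If $\gamma$ and the support of $x$ lie below a node $\omega$ with $|\omega|\ge k-l$, we can take $i>|\omega|$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples $\gamma_\nu\in\Omega_{k_\nu}$ for $r=\nu$ and $\delta=1/\nu$, with $k_\nu\to\infty$, and work in $\cE$. The measure $\xi(x)=(Q^\cU x)(\gamma)$, where $\gamma=(\gamma_\nu)$, is nonzero.

A \emph{state} is a pair $\sigma=(i,t)$ with $i\le0$ and $t\ge1$. We well-order the states by declaring $(i,t)<(i_1,t_1)$ if $i>i_1$, or if $i=i_1$ and $t<t_1$. Define a positive measure by $\kappa_\sigma(x)=(M_i^tx)(\gamma)$ on each relative level $i'\ge i$, and let it vanish on the other levels. By \eqref{eq:nested}, composing $\kappa_\sigma$ with $M_{i_1}^{t_1}$ gives $\kappa_{\sigma'}$ with $\sigma'\ge\sigma$, and $\sigma'>\sigma$ if $i_1\le i$.

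By \eqref{eq:dom} and the Lebesgue decomposition, $\xi$ is an absolutely convergent sum $\sum_\sigma\xi_\sigma$ with $\xi_\sigma\ll\kappa_\sigma$. Let $\sigma=(i,t)$ be the least state with $\xi_\sigma\ne0$. In the situation of the last assertion, let $i_0$ be the relative level of $\omega$. By \ref{N1}, states with first entry at most $i_0$ give no mass to the nodes below $\omega$, whereas $\xi$ does. So in that case $i>i_0$.

Choose $x$ in the unit ball of some $\cE_{i'}$ with $\xi_\sigma(x)\ne0$. Using \ref{N2} in the variable $k_\nu+i$, restrict $x$ to a set which has full measure for $\kappa_\sigma$ and is null for all later states. Then
\[
\kappa_{\sigma'}(|x|)=0\qquad(\sigma'>\sigma).
\]
Apply \eqref{eq:dom} with $y$ equal to $\kappa_{\sigma'}$ multiplied by the signs of $Qx_\nu$. It gives $\kappa_{\sigma'}(|Q^\cU x|)=0$ on every level, for all $\sigma'>\sigma$. Since $Q^\cU$ is idempotent,
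\[
0\ne\xi_\sigma(x)=\xi(x)=\xi(Q^\cU x)=\xi_\sigma(Q^\cU x).
\]
So $\kappa_\sigma(|Q^\cU x|)>0$ on some relative level $i''$. By \eqref{eq:dom} again, $\min(i',i'')>i$.

Let $F_\nu$ be the set of nodes below an arbitrary subset of $\Omega_{k_\nu+i}$, and write $F=(F_\nu)$. On the level $i''$ we have
\[
\kappa_\sigma\bigl(\one_{F^c}|Q^\cU\one_Fx|\bigr)=0.
\]
Indeed, in \eqref{eq:dom} the operators $M_{i_1}$ with $i_1>i$ preserve $F$, while the others lead to states later than $\sigma$. By \eqref{eq:decouple}, the positive number $\kappa_\sigma(|Q^\cU x|)$ does not change when $Q$ is replaced by its block diagonal part with respect to the subtrees of the nodes of $\Omega_{k_\nu+i}$. On each of these subtrees $\kappa_\sigma$ is uniform. Hence $\lim_\cU(M_{k_\nu+i}^t\mu_r)(\gamma_\nu)>0$ for $r=\max(i',i'')-i$. This contradicts the choice of $\gamma_\nu$.
\end{proof}

\begin{lemma}\label{lem:children}
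For $c>0$ and $l\ge1$ there are $\delta>0$ and $r$ such that, if $|\omega|$ is large and $\mu_l(\omega)\ge c$, then the mean of $\mu_r$ over the children of $\omega$ is at least $\delta$.
\end{lemma}

\begin{proof}
By the definition of $\mu_l$, there is an $x$ below $\omega$ such that $|Qx(\gamma)|\ge c/(2l^2)$ for a proportion at least $c/(2l^2\norm Q)$ of the nodes $\gamma$ below $\omega$ in one of the next $l$ levels. Apply the last part of Lemma \ref{lem:lowest} to these nodes, sum over the boundedly many pairs $(i,t)$, and average over $\gamma$. For $i>|\omega|$, the operator $M_i$ preserves the mean below $\omega$. So, for some $i\in(|\omega|,|\omega|+l]$, the mean of $\mu_r$ over the nodes of $\Omega_i$ below $\omega$ is bounded below by a positive constant depending only on $c,l,Q$. Now apply \eqref{eq:mean} to each child of $\omega$.
\end{proof}

\begin{proposition}\label{prop:persist}
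If $Q$ has infinite rank, there are $\delta>0$ and $r$ such that, for every large $k$, the mean of $\mu_r$ over the children of some node of $\Omega_{k-1}$ is at least $\delta$.
\end{proposition}

\begin{proof}
Fix $l$ with $2^{1-l}\norm Q\le1/4$. Call a level $k$ \emph{active} if some $\gamma\in\Omega_k$ satisfies the hypothesis of Lemma \ref{lem:lowest} with this $l$ and $c=1/2$. Suppose that $0\ne x=Q^\cU x\in\cE$, and that $x$ attains its norm on the relative level $i$. Truncating $x$ and using \ref{L2}, we see that
\begin{equation}\label{eq:active}
k_\nu+i\text{ is active for $\cU$-almost all $\nu$}.
\end{equation}

We first show that infinitely many levels are active. If not, \eqref{eq:active} gives $Q^\cU=0$ for every choice of $(k_\nu)$ and $\cU$. With \ref{L2}, this implies
\begin{equation}\label{eq:small}
\sup\{\norm{Qx}_\infty:x\in B_{Y_j}\}=o(1).
\end{equation}
Let $F$ be a union of zones of stage $j$, let $x\in B_{Y_j}$, and fix $r$. For large $j$, a word of length less than $r$ cannot carry $\one_Fx$ to distance $r$ from $F$. So, by \eqref{eq:GM}, the part of $Q\one_Fx$ at distance at least $r$ from $F$ has norm at most $2^{-r}\norm Q+o(1)$. The rest of $\one_{F^c}Q\one_Fx$ lies in three stages and meets no core, so its norm is $o(1)$ by \eqref{eq:sup} and \eqref{eq:small}. As $r$ is arbitrary, $\norm{\one_{F^c}Q\one_Fx}=o(1)$.

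Let $A_j\colon Y_j\to Y_j$ be the block diagonal part of $Q$ with respect to the zones of stage $j$. By \eqref{eq:decouple}, $\norm{Q|_{Y_j}-A_j}=o(1)$. Hence $\norm{A_j^2-A_j}=o(1)$, and $A_j$ is within $o(1)$ of the idempotent $\widehat A_j$, which commutes with it. Each zone carries the supremum norm, so the spectral radius of $A_j$ is $o(1)$ by \eqref{eq:small}. Thus $\widehat A_j=0$ for large $j$, and $\norm{Q|_{Y_j}}\to0$. By Proposition \ref{prop:GM}(b), $Q$ has finite rank, a contradiction.

Next we show that the active levels have bounded gaps. Suppose that $k_\nu\to\infty$ is active and the following $\nu$ levels are not. Lemma \ref{lem:lowest} and a bounded number of applications of Lemma \ref{lem:children} give nodes $\omega_\nu\in\Omega_{k_\nu}$ with $\liminf_\nu\mu_r(\omega_\nu)>0$ for some $r$. So there is an $x\in\cE$, supported on one level below $(\omega_\nu)$, with $Q^\cU x\ne0$. By \ref{N1}, $M_i^t|x|=0$ for $i\le0$. By \eqref{eq:dom}, $Q^\cU x$ is then supported on the positive relative levels. This contradicts \eqref{eq:active}.

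Finally, given a large $k$, take an active level at bounded distance before $k$. Apply Lemma \ref{lem:lowest} there, and then Lemma \ref{lem:children} a bounded number of times.
\end{proof}

We can now put the two halves of the construction together.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $x$ be the indicator of the children of a node $u$. By \eqref{eq:blocks} and \ref{N1}, $Px=1+o(1)$ on these children. By \eqref{eq:eta} and \eqref{eq:sup}, $\norm{(\widehat R-P)x}=o(1)$. Hence
\begin{equation}\label{eq:present}
\mu_1^{\widehat R}(u)\ge1/2\quad\text{whenever $|u|$ is large}.
\end{equation}
In particular $\widehat R$ is not compact, so $Z$ is infinite-dimensional.

Suppose that $Z$ is decomposable. Then $\widehat R=Q+Q'$, where $Q$ and $Q'$ are projections of infinite rank with $QQ'=Q'Q=0$. Choose $\delta\le1/4$ and $r$ for which Proposition \ref{prop:persist} holds for both. Let $j\ge\max(r,2\norm Q)$ be large, and let $k$ be the marked level of stage $j$ given by Proposition \ref{prop:tests} for $\mathcal T=\{Q,\widehat R,B,D\}$.

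Say that $Q$ is \emph{present} at $p\le p_k$ if the mean of $\mu_r^Q(p,v)$ over $v\in V$ is at least $\delta$, and likewise for $Q'$. By Proposition \ref{prop:persist}, each of them is present at some $p$. By \eqref{eq:present}, at least one is present at every $p$. So, after exchanging their names if necessary, there is a $p$ such that $Q$ is present at $p$ and $Q'$ at $p+1$. For large $j$, the sets
\[
V_0=\{v:\mu_r^Q(p,v)\ge\delta/2\},\qquad V_1=\{v:\mu_r^{Q'}(p+1,v)\ge\delta/2\}
\]
have density at least $1/j$. Take $e\in\cH$ as in Lemma \ref{lem:sparse}(ii). Since $r\le j$, the number $\mu_r^Q(u)$ is at most $r^2$ times the Euclidean norm of the compression of $Q$ to $H_u$, and similarly for $Q'$. Therefore
\begin{equation}\label{eq:both}
\begin{gathered}
\text{on every site $(p,e,g)$, the compressions of both $Q$ and $Q'$}\\
\text{have Euclidean norm at least $\delta/(2r^2)$.}
\end{gathered}
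\end{equation}

For a box $\iota$, put $\pi(\iota)=(k,p,(e,\iota,0))$, and give $\iota$ the colour containing $Q_{\pi(\iota)}$. Let $\iota$ be as in \ref{B2}, and write $\pi=\pi(\iota)$ and $A=Q_\pi$. By \eqref{eq:matrix},
\[
\norm{A(\beta+\mathbf e_i,\alpha+\mathbf e_i)-A(\beta,\alpha)}\le\tau
\]
whenever all the indices lie in $\Lambda$. The bound for $Q$ on the test $(k,p,(e,\iota,i))$, together with \eqref{eq:matrix}, gives $\norm{A(\beta,\alpha)}\le j\tau$ whenever $\beta_i<\alpha_i$. So the polynomial $F(\lambda)=\sum_{\alpha\in\Lambda}A(\alpha,0)\lambda^\alpha$ satisfies
\[
\norm{A-F^{[n]}}\le n^d(dn+j)\tau=1/j.
\]

Lemma \ref{lem:invariant} and Proposition \ref{prop:tests} give $\widehat R_\pi=R_\pi+B_\pi D_\pi+o(1)=\Pi^{[n]}+o(1)$. They also show that $A^2$, $A\Pi^{[n]}$ and $\Pi^{[n]}A$ are all within $o(1)$ of $A$. Apply Subsection \ref{sub:idem} to $(\Pi F\Pi)^{[n]}$. We obtain an idempotent $A'=A+o(1)$, which is the Toeplitz matrix of a real power series and satisfies $A'=A'\Pi^{[n]}=\Pi^{[n]}A'$. For large $j$ we have $\norm{A'}\le j$. By Lemma \ref{lem:bundle}, $A'(0,0)$ is either $0$ or $\Pi_0$.

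In the first case the compression of $Q$ to the site $(p,e,\iota(0))$ has Euclidean norm $o(1)$. In the second case the same is true of $Q'=\widehat R-Q$. Both contradict \eqref{eq:both} when $j$ is large. Hence $Z$ is indecomposable.
\end{proof}

\end{document}
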